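# Uniform Open Image for Abelian Varieties Outside a Subpolynomial Set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the uniform version of Serre's open image theorem holds in every dimension, apart from subpolynomially many exceptions. Consider principally polarized abelian varieties of dimension $g$ over number fields of bounded degree, with Faltings height at most $\log B$. Outside $O(B^\varepsilon)$ geometric isomorphism classes, those with endomorphism ring $\mathbb Z$ satisfy the Mumford–Tate conjecture and a uniform adelic index bound, and those that are geometrically simple have uniformly bounded torsion. Both statements follow from a specialization theorem for an arbitrary abelian scheme over an arbitrary smooth base.

## 1. Introduction and Statement of Results

### 1.1. Background

Serre [Ser72] proved that the adelic Galois image of a non-CM elliptic curve over a number field is open, and asked whether its exceptional primes are bounded independently of the curve. The same problem arises for a principally polarized abelian variety (PPAV) of any dimension.

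**Question.** *How many PPAVs of a given dimension, over number fields of a given degree, have an adelic Galois image of large index?*

One expects that there are none, if the index is measured in the right group. For elliptic curves, Turcas [Tur26] deduces this from the Bombieri–Lang conjecture. He also reports a December 2026 announcement, without proofs, of both statements; we make no use of it. In higher dimension the expectation includes the Mumford–Tate conjecture and uniform boundedness of torsion.

The known statistical results concern families. Following work of Duke [Duk97], Jones [Jon10] and Zywina [Zyw10] on elliptic curves, Landesman, Swaminathan, Tao and Xu [LSTX] treated families with big monodromy over an open subset of projective space. They showed that the image is as large as possible outside a proportion $O((\log B)^{-n})$ of the points of height at most $B$, for every $n$. Zywina [Zyw19b] removed the monodromy hypothesis, obtaining bounded index on a set of density one. These theorems need a rational base and a fixed number field, and they allow the exceptions to be almost as numerous as the points themselves.

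Other results address parts of the question. Over any base, Cadoret [Cad15] showed that $\ell$-adic openness of a specialization implies adelic openness. Over a curve, Cadoret and Tamagawa [CT] bounded the $\ell$-adic index for each fixed $\ell$. Counting points on modular covers of a curve gives good bounds for elliptic curves with non-maximal image [CGJ11] and for non-simple fibers [EEHK09, Fu24]. Memariansorkhabi [Mem26] bounds the growth of rational points on each individual torsion cover of a Hilbert modular variety.

### 1.2. Main Results

All number fields lie in $\overline{\mathbb Q}\subset\mathbb C$. Let $A$ be an abelian variety of dimension $g$ over a number field $F$, and put $n=2g$. A basis of $H_1(A(\mathbb C),\mathbb Z)$ gives a representation $\rho_A\colon G_F\to \mathrm{GL}_n(\widehat{\mathbb Z})$. We write $h_{\rm Fal}$ for the stable Faltings height.

For a connected semisimple group $S\subset \mathrm{GL}_{n,\mathbb Q}$, let $S^+$ be the group of elements of $\mathrm{GL}_n(\widehat{\mathbb Z})$ that lift to finite adelic points of the simply connected cover of $S$. For example, $\mathrm{Sp}_{2g}^+=\mathrm{Sp}_{2g}(\widehat{\mathbb Z})$.

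**Theorem 1.1.** *Fix $g,e\ge1$ and $\varepsilon>0$. There is a constant $C$ such that, for every $B\geq 1$, there is a set $\mathscr E_B$ of at most $CB^\varepsilon$ isomorphism classes over $\overline{\mathbb Q}$ with the following property. Let $A$ be a $g$-dimensional PPAV over a number field $F$ of degree at most $e$, with $h_{\rm Fal}(A)\le\log B$ and $A_{\overline{\mathbb Q}}\notin\mathscr E_B$.*

*(a) Suppose that $\operatorname{End}(A_{\overline{\mathbb Q}})=\mathbb Z$, or more generally that the derived group $S$ of the Mumford–Tate group $\mathrm{MT}(A)$ is $\mathbb Q$-simple. Then the Mumford–Tate conjecture holds for $A$, and*
$$[S^+:S^+\cap\rho_A(G_F)]\le C.$$
*In particular, if $\mathrm{MT}(A)=\mathrm{GSp}_{2g}$, then $[\mathrm{GSp}_{2g}(\widehat{\mathbb Z}):\rho_A(G_F)]\le C$.*

*(b) If $A$ is geometrically simple, then $\#A(F)_{\rm tors}\le C$.*

Here "$\mathbb Q$-simple" means nontrivial and almost simple over $\mathbb Q$. For comparison, the number of classes with $\mathrm{MT}(A)=\mathrm{GSp}_{2g}$ is at least a positive power of $B$, already for $F=\mathbb Q$. This follows by applying [LSTX] to hyperelliptic Jacobians.

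Now let $K$ be a number field, let $X\subset\mathbb P^r_K$ be a smooth locally closed subvariety, and let $A\to X$ be an abelian scheme of relative dimension $g$. Write $h$ for the absolute logarithmic height, and put
$$X(e,B)=\{u\in X(\overline K):[K(u):K]\le e,\ h(u)\le \log B\}.$$
Let $\Pi_u=\rho_{A_u}(G_{K(u)})$. If $u$ is a smooth point of a subvariety $V$, let $\Delta_V\subset\mathrm{GL}_n(\widehat{\mathbb Z})$ be the geometric monodromy group of $V^{\rm sm}$, based at $u$. The degree of $V$ is the degree of its projective closure.

**Theorem 1.2.** *Fix $A\to X$, $e\geq1$ and $\varepsilon>0$. There is a constant $C$ such that, for every $B\ge1$, there are at most $CB^\varepsilon$ irreducible subvarieties of $X_{\overline K}$, of degree at most $C$, with the following property. Every $u\in X(e,B)$ is a smooth point of one of them, say $V$, for which*
$$[\Delta_V:\Delta_V\cap\Pi_u]\le C .$$

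Some of these subvarieties may be points. Nothing is assumed about the monodromy of the family or the birational geometry of $X$.

The proof works on one subvariety $V$ at a time. As in [LSTX] and [Zyw19b], the primes $\ell$ fall into three ranges.

1. For bounded $\ell$, a point with small $\ell$-adic image lifts to one of boundedly many covers of $V$ of large degree. The determinant method places all such points on a hypersurface of degree $O(B^\varepsilon)$.
2. The same argument handles all $\ell\le B^\delta$ together, for a small $\delta>0$, because our estimate is polynomial in the level of the cover.
3. For $\ell>B^\delta$, we prove an effective open image theorem relative to the geometric monodromy of $V$.

We then cut $V$ by the hypersurface and repeat. The constants stay uniform because subvarieties of bounded degree have only finitely many monodromy groups.

**Remark.** The determinant method is due to Bombieri–Pila [BP89] and Heath-Brown [HB02]. The idea of strengthening it with étale covers, and of covering points by $O(B^\varepsilon)$ subvarieties, comes from work of Ellenberg–Lawrence–Venkatesh [ELV] and Brunebarbe–Maculan [BM] on integral points. Step 3 is a relative form of Zywina's theorem [Zyw19a], which builds on Serre and Wintenberger. Our constant $C$ depends on $\varepsilon$, and we do not prove that the exceptional sets are finite.

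**Remark.** Step 3 needs one small prime with generic Frobenius. We obtain it from the zero-free half-plane for Dedekind zeta functions, proved in a recent preprint of Cureton and Thorner (Theorem 3.4). Theorem 1.1(b) does not depend on that input. For $e=1$, Appendix A replaces it by a sieve in two cases: Theorem 1.2 when $A[4]$ is constant, and Theorem 1.3 and Corollary 1.4 below for families with big monodromy.

### 1.3. Applications

Let $\Pi_X\subset \mathrm{GL}_n(\widehat{\mathbb Z})$ be the image of $\pi_1(X)$. Let $S_V$ be the neutral component of the Zariski closure of the topological monodromy group of $V^{\rm sm}$.

**Theorem 1.3.** *Suppose that $X$ is geometrically connected, and fix $e$ and $\varepsilon$. There are a constant $C$ and a proper closed subset $Z\subset X$ such that, for every $B\geq1$, the points $u\in X(e,B)\setminus Z$ with $[\Pi_X:\Pi_u]>C$ lie on at most $CB^\varepsilon$ subvarieties $V$ of degree at most $C$, each with $S_V$ a proper normal subgroup of $S_X$.*

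*If $S_X$ is $\mathbb Q$-simple, the corresponding fibers $A_u$ fall into at most $CB^\varepsilon$ isomorphism classes over $\overline K$.*

The first assertion recovers the density theorem of [Zyw19b] with a power saving. The second applies to a non-isotrivial family of PPAVs with *big monodromy*, meaning that $\Pi_X$ is open in $\mathrm{GSp}_{2g}(\widehat{\mathbb Z})$, since then $S_X=\mathrm{Sp}_{2g}$. It also describes the exceptions to the sharp index bound of [LSTX]. Commutator subgroups are always taken to be closed.

**Corollary 1.4.** *Suppose that $X$ is geometrically connected and that $A\to X$ is a non-isotrivial family of PPAVs with big monodromy and $g\ge2$. For each $\varepsilon>0$ there is a thin set $\Omega\subset X(K)$ such that the fibers $A_u$ with*
$$u\in X(1,B)\setminus\Omega\quad\text{and}\quad[\Pi_u,\Pi_u]\ne[\Pi_X,\Pi_X]$$
*fall into $O(B^\varepsilon)$ isomorphism classes over $\overline K$.*

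For $K=\mathbb Q$, equality of these commutator subgroups says exactly that $[\Pi_X:\Pi_u]$ takes the minimal value $\delta_{\mathbb Q}$ of [LSTX, Theorem 1.1].

Section 2 contains the group theory, and Section 3 the background on families and Frobenius elements. We prove Theorem 1.2 in Section 4 and deduce the other results in Section 5. Appendix A contains the sieve.

## 2. Subgroups Normalizing a Semisimple Group

### 2.1. Notation

For a closed subgroup $P\subset\mathrm{GL}_n(\widehat{\mathbb Z})$, let $P_\ell$ be its $\ell$-adic projection and $P(m)$ its reduction modulo $m$. We regard $\mathrm{GL}_n(\mathbb Z_\ell)$ as a direct factor of $\mathrm{GL}_n(\widehat{\mathbb Z})$.

Fix a finitely generated group $\Gamma\subset\mathrm{GL}_n(\mathbb Z)$ whose Zariski closure has semisimple neutral component $S$. Let $\Delta$ be the closure of $\Gamma$ in $\mathrm{GL}_n(\widehat{\mathbb Z})$, and let $N$ be the normalizer of $S$ in $\mathrm{GL}_n$. The group $N^\circ$ is reductive. Its Lie algebra is $\mathfrak n=\mathfrak s\oplus\mathfrak z$, where $\mathfrak s=\operatorname{Lie}S$ and $\mathfrak z$ is the centralizer of $\mathfrak s$. Integral models are obtained by Zariski closure in $\mathrm{GL}_{n,\mathbb Z}$.

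For large $\ell$, let $S(\mathbb F_\ell)^+$ be the group generated by the elements $\exp y$ with $y\in\mathfrak s(\mathbb F_\ell)$ nilpotent. We use the following standard facts.

- The nilpotent elements span $\mathfrak s(\mathbb F_\ell)$.
- The group $S(\mathbb F_\ell)^+$ is perfect, and its simple quotients are of Lie type in characteristic $\ell$.
- Its preimage in $S(\mathbb Z_\ell)$ is $S^+_\ell$.
- Its proper subgroups have index at least $\ell$, because it is generated by elements of order $\ell$.

A finite-index subgroup of $\Gamma$ lifts to the simply connected cover of $S$. Strong approximation [Nor87, Theorem 5.4] therefore shows that **$\Delta$ and $S^+$ are commensurable**. In particular $S_\ell^+\subset\Delta$ for large $\ell$.

### 2.2. From Finite Level to the Adelic Group

In the next two lemmas, $P\subset\mathrm{GL}_n(\widehat{\mathbb Z})$ is any closed subgroup with $P_\ell\subset N(\mathbb Q_\ell)$. We assume nothing about its image in $N/S$. This matters because a subvariety may carry a constant abelian factor whose Galois image we do not control.

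**Lemma 2.1.** *If $\ell$ is large in terms of $S$ and $P(\ell)\supset S(\mathbb F_\ell)^+$, then $P\supset S_\ell^+$.*

*Proof.* We first claim that a closed subgroup $Q\subset S_\ell^+$ surjecting onto $S(\mathbb F_\ell)^+$ equals $S_\ell^+$. If $x\in Q$ reduces to $\exp y$ with $y$ nilpotent, then $x^\ell\equiv1+\ell y\pmod{\ell^2}$ for $\ell>2n$. So $Q$ contains the first congruence subgroup modulo $\ell^2$. Taking $\ell$-th powers gives all higher congruence layers, which proves the claim. It follows that $S_\ell^+$ is perfect.

Choose a representation $\theta$ of $N$ with kernel $S$, and spread it out over $\mathbb Z_\ell$ for large $\ell$. Let $P'\subset P_\ell$ be the preimage of $S(\mathbb F_\ell)^+$. Then $\theta(P')$ is trivial modulo $\ell$, hence pro-$\ell$. Since $S(\mathbb F_\ell)^+$ is perfect, $P'\cap S$ still surjects onto it. The claim gives $P_\ell\supset S_\ell^+$.

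Let $Q=P\cap\mathrm{GL}_n(\mathbb Z_\ell)$. Then $P_\ell/Q$ is a subquotient of $\prod_{p\ne\ell}\mathrm{GL}_n(\mathbb Z_p)$. If $Q\not\supset S_\ell^+$, some simple quotient of $S_\ell^+$ is a subquotient of $\mathrm{GL}_n(\mathbb F_p)$ for a prime $p\ne\ell$. This simple group is of Lie type in characteristic $\ell$. For $\ell$ large in terms of $n$, no such group is a subquotient of any $\mathrm{GL}_n(\mathbb F_p)$ with $p\neq \ell$ [Ser13, §6]. ∎

**Lemma 2.2.** *Fix a prime $\ell$ and an integer $k\ge1$. There are $j\geq1$ and an open subgroup $L_\ell$ of $S(\mathbb Q_\ell)$, contained in $\Delta$ and independent of $P$, such that*
$$[\Delta(\ell^j):\Delta(\ell^j)\cap P(\ell^j)]\le k\quad\Longrightarrow\quad P\supset L_\ell .$$

*Proof.* Put $U=1+\ell^2M_n(\mathbb Z_\ell)$. Let $J$ be the intersection of $U$, of $S(\mathbb Q_\ell)$, and of the finitely many open subgroups of $\Delta_\ell$ of index at most $k$. It is open in $S(\mathbb Q_\ell)$. Put $H=P_\ell\cap U$. For $j\ge2$, the hypothesis says that every element of $J$ is congruent modulo $\ell^j$ to an element of $H$.

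The group $H$ is torsion-free of rank at most $n^2$. It therefore has a uniform open normal subgroup $H_0$ of index dividing $\ell^a$, with $a$ depending only on $n$ [DDMS, Theorems 3.10 and 4.5]. Then $\mathfrak h=\log H_0$ is a $\mathbb Z_\ell$-submodule of $\mathfrak n_{\mathbb Q_\ell}$. It is stable under $\operatorname{Ad}H$ and contains $\ell^a\log H$.

Let $\pi\colon\mathfrak n\to\mathfrak s$ be the projection. The $J$-module $\mathfrak s$ is semisimple with no trivial constituent, while $\mathfrak z$ is trivial. Hence
$$\ell^b\pi=\sum_i c_i\operatorname{Ad}(x_i)$$
for some $b\ge 0$, $c_i\in\mathbb Z_\ell$ and $x_i\in J$. Replace each $x_i$ by a congruent element of $H$. This gives an operator $\omega$ that preserves $\mathfrak h$, $\mathfrak s$ and $\mathfrak z$, and tends to $\ell^b\pi$ as $j\to\infty$, uniformly in $P$.

Let $\phi\in\mathbb Z_\ell[t]$ be the characteristic polynomial of $\omega$ on $\mathfrak z$. Then $\phi(\omega)$ preserves $\mathfrak h$, kills $\mathfrak z$, and tends to $\ell^{b\dim\mathfrak z}\pi$. Choose elements $y_i\in J$ whose logarithms form a basis of $\mathfrak s$, and congruent elements $y_i'\in H$. The vectors $\phi(\omega)(\ell^a\log y_i')$ lie in $\mathfrak h\cap\mathfrak s$ and tend to $\ell^{a+b\dim\mathfrak z}\log y_i$. So for large $j$, the module $\mathfrak h$ contains a fixed lattice in $\mathfrak s$. Thus $P_\ell$ contains a fixed open pro-$\ell$ subgroup $J'$ of $S(\mathbb Q_\ell)$.

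Choose a pro-$\ell$ subgroup of $P$ that projects onto $J'$. For $p\ne\ell$, its image in $\mathrm{GL}_n(\mathbb Z_p)$ is a finite $\ell$-group. By Zassenhaus's theorem on solvable linear groups, this image has derived length at most some $n'$ depending only on $n$. Hence $P$ contains the $n'$-th derived subgroup of $J'$, which is open because $\mathfrak s$ is perfect. Let $L_\ell$ be its intersection with $\Delta$. ∎

**Lemma 2.3.** *The group $\mathrm{GL}_n(\mathbb F_\ell)$ has at most $\ell^{\,n^2(2n^2+1)}$ subgroups.*

*Proof.* An $\ell$-subgroup has order at most $\ell^{n^2}$, so it needs at most $n^2$ generators. A $p$-subgroup with $p\ne\ell$ is monomial over $\overline{\mathbb F}_\ell$, so it needs at most $2n$. A finite group whose Sylow subgroups are generated by $d$ elements is generated by $d+1$ elements [Gur89]. So every subgroup is generated by $2n^2+1$ elements. ∎

### 2.3. Generic Elements

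Call a semisimple element $\varphi$ of $N$, over a field of characteristic zero, *$S$-generic* if the Zariski closure of $\langle\varphi\rangle$ contains a maximal torus of $S$.

Fix a maximal torus $T\subset N^\circ$ over $\mathbb Q$. Its weights $w_1,\dots,w_n$ on the standard representation generate its character group. For $b\ge1$ put
$$\Psi_b=\prod_\chi(\chi-1),$$
where $\chi$ runs over the characters $\prod w_i^{m_i}$ with $|m_i|\le b$ that are nontrivial on $T\cap S$.

This function is invariant under the Weyl group and the Galois group. It therefore extends to a regular class function on $N^\circ$, defined over $\mathbb Q$. It does not vanish identically on any coset of $S$ in $N^\circ$. A closed subgroup of a torus is cut out by characters, so a semisimple element $\varphi\in N^\circ$ is $S$-generic if and only if $\Psi_b(\varphi)\ne0$ for all $b$.

## 3. Background on Families and Frobenius Elements

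### 3.1. Monodromy and Heights

Let $V\subset X$ be a $K$-irreducible closed subvariety, and let $u\in V^{\rm sm}(\overline K)$. Let $\Pi_V$ be the image of $\pi_1(V^{\rm sm},u)$. Let $\Gamma_V\subset\mathrm{GL}_n(\mathbb Z)$ be the image of $\pi_1(V^{\rm sm}(\mathbb C),u)$.

The closure of $\Gamma_V$ is $\Delta_V$, which is normal in $\Pi_V$, and $\Pi_u\subset\Pi_V$. These groups do not change when $V^{\rm sm}$ is replaced by a dense open subset containing $u$. The group $S_V$ is semisimple [Del71, 4.2.9], so Section 2 applies to $\Gamma_V$. If $S_V=1$, the fibers of $A$ over the geometric component through $u$ are isomorphic.

Fix an embedding $A\subset X\times\mathbb P^{r_1}$ given by a symmetric line bundle. There is a constant $c$ such that, for every $u\in X(\overline K)$ and every torsion point $P$ of $A_u$,
$$h_{\rm Fal}(A_u)\le c(1+h(u)),\qquad h(P)\le c(1+h(u)).\tag{3.1}$$
The first inequality follows from Zarhin's trick and Faltings's comparison of $h_{\rm Fal}$ with the height on the moduli space [Fal83]. The second is the Silverman–Tate theorem [DGH21, Appendix A].

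### 3.2. Subvarieties of Bounded Degree

Fix $D$. Consider the affine space of $\binom{r+D}{r}$-tuples $t$ of forms of degree $D$ on $\mathbb P^r$, and let $Z_t$ be the common zero set of $t$. The condition that $Z_t$ be equidimensional of positive dimension, with $Z_t\cap X$ dense in it, is constructible.

Resolve singularities over a generic point, spread out, and apply noetherian induction. This partitions the constructible set into finitely many smooth affine varieties $T$. Each has a smooth affine model $\mathcal T$ over a localization of $\mathcal O_K$, and the reduced family $\mathcal Z\to\mathcal T$ of the $Z_t$ has a fiberwise dense open subset $\mathcal V$ with the following properties.

1. $\mathcal V$ is the complement in $\mathcal Z$ of a hypersurface, so it is affine.
2. $\mathcal V_K\subset X\times T$, and the pullback of $A$ extends to an abelian scheme over $\mathcal V$.
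3. $\mathcal V$ is the complement of a relative normal crossings divisor in a smooth proper $\mathcal T$-scheme.
4. If the fibers have dimension $d$, there are $d+1$ linear forms with constant coefficients and no common zero on $\mathcal Z$.

We call the maps $\mathcal V\to\mathcal T$ the *standard families of degree $D$*. By (3), the map $\mathcal V(\mathbb C)\to T(\mathbb C)$ is a locally trivial fibration. So the components of the fibers give only finitely many groups $\Gamma_V$ up to conjugacy. If $X$ is geometrically connected, this holds even up to conjugacy in $\Gamma_X$.

Suppose that $(u,t)\in\mathcal V(F)$, where $[F:\mathbb Q]$ is bounded and $h(u),h(t)\ll\log B$. The affine coordinates of this point have height $O(\log B)$. Hence
$$(u,t)\text{ is an integral point of }\mathcal V\text{ away from a set of primes }p\text{ with }\textstyle\sum\log p\ll\log B.\tag{3.2}$$

### 3.3. Frobenius Elements

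The Frobenius of an abelian variety at a prime of good reduction acts semisimply. The lattice of multiplicative relations among its eigenvalues belongs to a finite list [Zyw19a, Proposition 2.6]. So, when the degree of the ground field is bounded, this lattice is generated by vectors with entries at most a fixed $b$. If a relation gives a character that is nontrivial on $T\cap S$, then so does one of these generators. This proves the following.

**Lemma 3.1.** *For this $b$, a Frobenius element $\varphi\in N^\circ(\mathbb Q_\ell)$ with $\Psi_b(\varphi)\ne0$ is $S$-generic.*

**Lemma 3.2.** *Suppose that $(u,t)\in\mathcal V(F)$ is integral at a prime $\mathfrak p\mid p$ of $F$. Let $\mathcal Y$ be the connected component through $u$ of the pullback of $\mathcal V$ along $t\colon\operatorname{Spec}\mathcal O_{\mathfrak p}\to\mathcal T$. Let $V$ be the component through $u$ of the fiber $\mathcal V_t$.*

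*(a) For $\ell\ne p$, the geometric $\ell$-adic monodromy group of the special fiber of $\mathcal Y$ is $\Delta_{V,\ell}$.*

*(b) If the $\ell$-adic Frobenius $\varphi_\ell$ of $A_u$ at $\mathfrak p$ is $S_V$-generic for one $\ell\neq p$, then it is so for all $\ell\ne p$.*

*Proof.* The $\ell$-power torsion covers are tame along the boundary, whose generic points have characteristic zero. By property (3) and tame specialization [SGA1, XIII], a connected tame cover of $\mathcal Y$ over the strict henselization has geometrically connected fibers. This gives (a).

Let $G_\ell$ be the Zariski closure of the arithmetic monodromy group of the special fiber. By (a), $G_\ell^\circ=S_VT_\ell$, where $T_\ell$ is the neutral component of the Zariski closure of $\langle\varphi_\ell\rangle$. So $\varphi_\ell$ is $S_V$-generic exactly when $\dim T_\ell=\operatorname{rank}G_\ell^\circ$.

Both numbers are independent of $\ell$, by an argument of Serre. The first is the rank of the group generated by the Frobenius eigenvalues. The second is the dimension of the image of $G_\ell$ under the characteristic polynomial map. By Chebotarev's theorem, this is the dimension of the Zariski closure of the set of Frobenius polynomials at closed points. These polynomials have integer coefficients and do not depend on $\ell$. ∎

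### 3.4. Two Arithmetic Inputs

**Theorem 3.3** (Masser–Wüstholz [MW95]; see [Zyw19a, Theorem 2.4]). *There are $c,\kappa$, depending only on $g$, with the following property. Let $A_0/F$ have dimension $g$, and let $\ell\ge c\max([F:\mathbb Q],h_{\rm Fal}(A_0))^{\kappa}$. Then $A_0[\ell]$ is a semisimple $G_F$-module with commutant $\operatorname{End}(A_0)\otimes\mathbb F_\ell$.*

**Theorem 3.4** (Cureton–Thorner [CuT26, Theorem 1.1]; see also [Liu26]). *The Dedekind zeta function of a number field has no zero with $\operatorname{Re}s>31/32$.*

We use Theorem 3.4 only through the resulting effective Chebotarev theorem [FSW26], in the following form. If $E/F$ is Galois and $[E:\mathbb Q]$ is bounded, then every conjugacy class contains the Frobenius of an unramified prime $\mathfrak p$ with
$$\mathbf N\mathfrak p\le c\,(\log 3|\operatorname{disc}E|)^c.\tag{3.3}$$
Here $c$ depends only on the degree bound.

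## 4. Proof of Theorem 1.2

### 4.1. Notation and Standing Assumptions

We fix $A\to X$ and $e$, and assume $B\ge3$. Subvarieties and hypersurfaces are defined over $K$. A *cut* of a $K$-irreducible variety $V$ is a hypersurface that does not contain $V$. We write $V(e,B)=V(\overline K)\cap X(e,B)$.

The theorem rests on two propositions. In the first, it is essential that $c$ does not depend on $\varepsilon$.

**Proposition 4.1.** *There is a constant $c$ with the following property. Let $V\subset X$ be closed and $K$-irreducible of dimension $d\ge1$. Let $m\ge1$, and let $H\subset\Pi_V(m)$ have index $k$. Then the smooth points $u\in V(e,B)$ for which $\Pi_u(m)$ is conjugate to a subgroup of $H$ lie on a cut of degree at most*
$$c\,(m\deg V\log B)^c\,B^{\,c/(k\deg V)^{1/d}} .$$
*For $m=1$, this holds for all points of $V(e,B)$.*

**Proposition 4.2.** *Fix $D$ and $\varepsilon>0$. There are constants $C,\delta>0$ and a finite set $\mathscr L$ of pairs $(\Gamma,L)$, where $L=\prod_\ell L_\ell$ is open in the closure of $\Gamma\subset \mathrm{GL}_n(\mathbb Z)$, with the following property.*

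*Every closed $K$-irreducible $V\subset X$ of positive dimension and degree at most $D$ has a cut of degree at most $CB^\varepsilon$ such that each $u\in V(e,B)$ off the cut satisfies:*

1. *$u$ lies in a fiber $\mathcal V_t$ of a standard family of degree $D$, which is dense in $V$ and has $t\in T(K)$ and $h(t)\le C\log B$;*
2. *in a suitable basis, $(\Gamma_V,L)\in\mathscr L$ for some $L$ such that $L_\ell\subset\Pi_u$ for all $\ell\le B^\delta$;*
3. *$L\subset\Pi_u$.*

### 4.2. Main Body of the Proof

*Proof of Theorem 1.2, assuming Propositions 4.1 and 4.2.* Let $c$ be as in Proposition 4.1, and put $\varepsilon_1=\varepsilon/(c+2)^r$. Choose $D$ with $c/D^{1/r}\le\varepsilon_1/2$.

We attach a cut to every closed $K$-irreducible $V$ of positive dimension. If $\deg V>D$, we use Proposition 4.1 with $m=1$, and the cut contains all of $V(e,B)$. If $\deg V\le D$, we use Proposition 4.2 with $\varepsilon_1$. In both cases the cut has degree at most $C_1(\deg V)^cB^{\varepsilon_1}$, with $C_1$ independent of $V$ and $B$.

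Let $\mathscr V_0$ be the set of irreducible components of $X$. Let $\mathscr V_{i+1}$ consist of the components of the intersections of the positive-dimensional members of $\mathscr V_i$ with their cuts. The process ends after at most $r$ steps. If $s_i$ is the sum of the degrees of the members of $\mathscr V_i$, Bézout's theorem gives
$$s_{i+1}\le C_1B^{\varepsilon_1}s_i^{c+1}.$$
Hence $s_i\ll B^{(c+2)^i\varepsilon_1}\le B^\varepsilon$.

Follow a point $u\in X(e,B)$ through this process. Either it reaches a zero-dimensional member, or it lies on a member $V$ but off its cut. In the second case $\deg V\le D$, and Proposition 4.2 gives $[\Delta_V:\Delta_V\cap\Pi_u]\le[\Delta_V:L]$, which is bounded. The required collection consists of the geometric components of all members that have dimension zero or degree at most $D$. ∎

In Section 5 we use that, when the subvariety attached to $u$ is not a point, conclusions (1)–(3) of Proposition 4.2 hold for it.

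### 4.3. The Determinant Method

**Lemma 4.3.** *Work over a complete non-archimedean field, and let $0<\varrho<1$. Let $P_1,\dots,P_s$ lie in at most $a$ discs, each with $d$ coordinates of absolute value at most $\varrho$. Suppose that on each disc the functions $\psi_1,\dots,\psi_s$ are power series in the coordinates with integral coefficients. Then, for every integer $t\ge1$,*
$$|\det(\psi_i(P_j))|\le\varrho^{\,t(s-at^d)}.$$

*Proof.* Expand each $\psi_i$ in the functions that equal a monomial on one disc and vanish on the others. Each nonzero term of the determinant involves $s$ distinct such functions. At most $at^d$ of them have degree less than $t$. ∎

**Lemma 4.4.** *Let $f\in K[x_1,\dots,x_d,z]$ be irreducible, of total degree at most $M$ and of degree $k\ge1$ in $z$. Let $\Sigma$ be the set of zeros $(x,z)$ of $f$ that have degree at most $e$ over $K$ and satisfy*
$$h(1:x)\le\log B,\qquad h(z)\le M\log B.$$
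*Then some nonzero $R\in K[x]$ of degree at most $c(M\log B)^cB^{c/k^{1/d}}$ vanishes on $\Sigma$. The constant $c$ depends only on $K$, $d$ and $e$.*

*Proof.* We let $c$ increase from line to line, and put $e'=e[K:\mathbb Q]$. If $f'\in K[x,z]$ is not divisible by $f$, elimination of $z$ gives a nonzero polynomial in $x$, of degree at most $M\deg f'$, that vanishes on the common zeros of $f$ and $f'$. Taking $f'=\partial f/\partial z$ disposes of the points where this derivative vanishes.

We may also assume that $f$ spans the space of polynomials of degree at most $\deg f$ that vanish on $\Sigma$; otherwise elimination finishes the proof. Normalize one coefficient of $f$ to be $1$. Cramer's rule then gives $h(f)\le cM^c\log B$.

*Choice of a prime.* Call a rational prime $p$ good for a remaining point $P$ if, at every place above $p$, both $f$ and $P$ are integral and $(\partial f/\partial z)(P)$ is a unit. The primes that are not good satisfy $\sum\log p\le cM^c\log B$. So $P$ has a good prime in $(Q,2Q]$, where
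$$Q=cM^c(\log B)B^{c/k^{1/d}} .$$

Fix embeddings $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$. The *type* of $P$ at $p$ is the set of pairs $(\sigma|_K,\overline{\sigma P})$ for $\sigma\in G_{\mathbb Q}$, where the bar denotes reduction. It has at most $e'$ elements, and their coordinates have degree at most $e'$ over $\mathbb F_p$. Sorting the points by their least good prime in $(Q,2Q]$ and their type gives at most $Q^c$ classes. Each class is $G_K$-stable.

*The determinant.* Put $E=2e'M^2$. Consider the $s=k\binom{E+d}{d}$ monomials $x^\alpha z^j$ with $|\alpha|\le E$ and $j<k$. Let $\Theta$ be the determinant of their values at $s$ points of one class. Then
$$h(\Theta)\le s\log s+s(E+kM)\log B\le csE\log B .$$

For each $\sigma\in G_{\mathbb Q}$, the conjugates of these points under $\sigma$ lie in at most $e'$ residue discs of $\sigma f=0$. On each disc, Hensel's lemma expresses $z$ as an integral power series in $x-x_0$, where $x_0$ is the Teichmüller lift. Ramification indices are at most $e'$, so our points satisfy $|x-x_0|\le p^{-1/e'}$.

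Apply Lemma 4.3 with $t=\lfloor(s/2e')^{1/d}\rfloor\ge k^{1/d}E/c$. It gives $|\sigma\Theta|_p\le p^{-st/2e'}$ for every $\sigma$. If $\Theta\ne0$, then $h(\Theta)\ge st(\log p)/2e'$, and hence $\log p\le c(\log B)/k^{1/d}$. This is false when the constant in $Q$ is large enough.

So all these determinants vanish. Therefore some nonzero linear combination of the monomials vanishes on the class, and by Galois descent it can be taken over $K$. Its degree in $z$ is less than $k$, so it is not divisible by $f$. Eliminate $z$, and multiply the resulting polynomials over all classes. ∎

### 4.4. Points on Torsion Covers

*Proof of Proposition 4.1.* The Chow form of $\overline V$ has degree at most $\deg V$ in each variable. So there are linear forms $\Lambda_0,\dots,\Lambda_d$, with integer coefficients in $[0,\deg V]$, that have no common zero on $\overline V$. Put $x_i=\Lambda_i/\Lambda_0$. Then $[K(V):K(x)]=\deg V$, and
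$$h(u)-O_V(1)\le h(1:x(u))\le h(u)+\log((r+1)\deg V).$$

Let $W\to V^{\rm sm}$ be the connected Galois cover with group $\Pi_V(m)$ that parametrizes bases of $A[m]$. Put $Y=W/H$. Each point $u$ in the statement lifts to a point $y\in Y(K(u))$. For $m=1$ we take $W=Y=V$. Put
$$\mu=[K(W):K(x)]\le m^{n^2}\deg V .$$
The Segre map embeds $W$ in a projective space $\mathbb P^{r'}$, with $r'$ independent of $V$ and $m$. By (3.1), a point of $W$ above $u$ has height at most $c(1+h(u))$.

*A primitive element of small height.* Put $\xi_a=\sum_i a^iX_i$, a linear form on $\mathbb P^{r'}$. For each $u$, there is an integer $a\in[0,r'\mu]$ such that $\xi_a$ vanishes at no point above $u$. At the cost of a factor $r'\mu+1$ in the degree of the cut, we fix $a$ and consider only such points $u$.

For some integer $a'\in[0,r'\mu^2]$, the function $\omega=\xi_{a'}/\xi_a$ has $\mu$ distinct conjugates over $K(x)$. The polynomial $\prod_{\tau\in H}(t-\tau\omega)$ then has $k\deg V$ distinct conjugates. So for some integer $a''\in[0,\mu^3]$, the function
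$$z=\prod_{\tau\in H}(a''-\tau\omega)$$
generates $K(Y)$ over $K(x)$. It is regular above the points under consideration, where it satisfies
$$h(z(y))\le c\mu^2(1+h(u)).\tag{4.1}$$

*The degree of its equation.* Let $f=\sum_i f_i(x)z^i$ be the minimal polynomial of $z$, with coprime $f_i\in K[x]$. It is irreducible, of degree $k\deg V$ in $z$. For $x$ in a dense open subset of $\mathbb A^d(\overline K)$, the roots of $f(x,\cdot)$ are values of $z$ above $x$. So (4.1) gives
$$h(f_0(x):f_1(x):\cdots)\le c\mu^3h(1:x)+O_{V,m}(1).$$
On a general line, the left side equals $(\max_i\deg f_i)\,h(1:x)+O(1)$. Hence $\deg f\le c\mu^3$.

If $\Lambda_0(u)\neq0$, then $(x(u),z(y))$ is a zero of $f$ of degree at most $e$. Apply Lemma 4.4 with $M=c\mu^3$, and with $(r+1)(\deg V)B$ in place of $B$. Homogenize $R$, substitute the forms $\Lambda_i$, and multiply by $\Lambda_0$. This gives the required cut. ∎

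### 4.5. Large Primes

**Proposition 4.5.** *Fix a connected semisimple group $S\subset\mathrm{GL}_{n,\mathbb Q}$ and an integer $e'$. There is a constant $\gamma$ with the following property.*

*Let $A_0/F$ have dimension $g$, with $[F:\mathbb Q]\le e'$. Choose a basis of $H_1(A_0(\mathbb C),\mathbb Z)$, and suppose that $\operatorname{End}(A_{0,\overline F})$ commutes with $S$. Let $\mathfrak p$ be a prime of good reduction, and let*
$$\ell>\max(h_{\rm Fal}(A_0),\mathbf N\mathfrak p)^\gamma .$$
*If the $\ell$-adic image normalizes $S$ and the Frobenius at $\mathfrak p$ is $S$-generic, then the mod-$\ell$ image contains $S(\mathbb F_\ell)^+$.*

*Proof.* Suppose not. Choose counterexamples $(A_i,\mathfrak p_i,\ell_i)$ for $\gamma=i$, and let $G_i\subset N(\mathbb F_{\ell_i})$ be their mod-$\ell_i$ images. Fix a nonprincipal ultrafilter, to which "almost all" refers.

The ultraproduct $\Bbbk$ of the fields $\mathbb F_{\ell_i}$ has characteristic zero. The ultraproduct $G$ of the groups $G_i$ is a subgroup of $N(\Bbbk)$. Let $R$ be the neutral component of its Zariski closure.

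*Step 1: $R$ is reductive, and every matrix commuting with $R$ commutes with $S$.* The group $G'=G\cap R$ has finite index in $G$ and is cut out by finitely many equations. By Łoś's theorem, it is the ultraproduct of subgroups $G_i'\subset G_i$ of that same index.

Apply Theorem 3.3 over the corresponding field extensions. For almost all $i$, the group $G_i'$ acts semisimply, and its commutant is spanned by endomorphisms of $A_i$. This commutant therefore commutes with $\mathfrak s(\mathbb F_{\ell_i})$. Both properties pass to $G'$, which is Zariski dense in $R$.

*Step 2: $R$ contains a maximal torus of $S$.* Let $j=[N:N^\circ]$. Let $\varphi_i\in N^\circ(\mathbb Z_{\ell_i})$ be the $j$-th power of Frobenius, and put $q_i=\mathbf N\mathfrak p_i$. Fix $b$. The number $\Psi_b(\varphi_i)$ is a product of boundedly many nonzero factors $\alpha-1$, where $\alpha$ is a monomial with bounded exponents in the Frobenius eigenvalues.

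Multiplying such a factor by a bounded power of $q_i$ gives an algebraic integer of degree at most $n!$. All its conjugates have size $q_i^{O(1)}$. For large $i$ its norm is less than $\ell_i$, so $\Psi_b(\varphi_i)$ is an $\ell_i$-adic unit.

Let $\varphi\in G$ be the ultraproduct of the reductions of the $\varphi_i$. Then $\Psi_b(\varphi)\ne0$ for all $b$. So the semisimple part of $\varphi$ is $S$-generic, and it lies in the Zariski closure of $G$.

*Step 3: $R\supset S$.* Work over $\overline\Bbbk$. The group $R_1=(R\cap S)^\circ$ is normal in $R$, hence reductive. By Step 2 it has maximal rank in $S$. Its center is diagonalizable and is normalized by the connected group $R$, so it commutes with $R$. By Step 1, it lies in the center of $S$.

Thus the roots of $R_1$ generate the root lattice of $S$. They form a closed symmetric subsystem, and such a subsystem contains every root in its integral span (Borel–de Siebenthal). Hence $R_1=S$.

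*Step 4: return to finite fields.* Let $\mathfrak g_i$ be the span of the logarithms of the unipotent elements of $G_i$, and let $\mathfrak g$ be the ultraproduct. Then $\mathfrak g$ normalizes $\mathfrak s$. It is stable under $G$, hence under $S$. So $[\mathfrak g,\mathfrak s]\subset\mathfrak s'$, where $\mathfrak s'=\mathfrak g\cap\mathfrak s$ is an ideal of $\mathfrak s$.

For almost all $i$, the unipotent elements of $G_i$ therefore act trivially on $\mathfrak s(\mathbb F_{\ell_i})/(\mathfrak g_i\cap\mathfrak s(\mathbb F_{\ell_i}))$. So $G_i$ acts on this space through a group of order prime to $\ell_i$. By Jordan's theorem, that group has an abelian subgroup of bounded index. It follows that $R$ acts on $\mathfrak s/\mathfrak s'$ through an abelian group. Since $R\supset S$, we get $\mathfrak s'=\mathfrak s$.

Thus $\mathfrak g_i\supset\mathfrak s(\mathbb F_{\ell_i})$ for almost all $i$. When $\ell_i$ is large in terms of $n$, Nori's theorem [Nor87, Theorems A and B] says that $G_i$ contains $\exp y$ for every nilpotent $y\in\mathfrak g_i$. Hence $G_i\supset S(\mathbb F_{\ell_i})^+$, a contradiction. ∎

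### 4.6. Completing the Proof

*Proof of Proposition 4.2.* Constants may now depend on $D$ and $\varepsilon$, but not on $V$ or $B$. We may assume that $B$ is large. Indeed, for bounded $B$ the set $X(e,B)$ is finite of bounded size, so $V(e,B)$ lies on a cut of bounded degree.

*Placing $V$ in a family.* If some form of degree $D$ vanishes on $V(e,B)$ but not on $V$, we are done. Otherwise the forms of degree $D$ vanishing on $V$ are the solutions of a linear system whose coefficients have height $O(\log B)$. The reduced echelon basis of this space is defined over $K$ and has height $O(\log B)$. It cuts out $\overline V$ as a set.

So $\overline V=Z_t$ for a point $t\in T(K)$ of a standard family, with $h(t)\ll\log B$. The complement of $\mathcal V_t$ lies on a cut of bounded degree. This gives (1). It also shows that, in a suitable basis, $\Gamma_V$ belongs to a fixed finite list.

*Choice of constants.* Let $c$ be as in Proposition 4.1, and choose $k$ with $c/k^{1/r}\le\varepsilon/2$. Choose $\ell_0\ge\max(k,2)$ so large that, for each $\Gamma$ in the list and each $\ell>\ell_0$, Lemma 2.1 and the facts of Section 2.1 hold, including $S_\ell^+\subset\Delta$.

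For $\ell\le\ell_0$, let $j_\ell$ and $L_\ell$ be given by Lemma 2.2. We can take the same $j_\ell$ for every $\Gamma$ in the list. For $\ell>\ell_0$, put $L_\ell=S_\ell^+$. By strong approximation, $L=\prod L_\ell$ is open in $\Delta$. This defines $\mathscr L$.

*Bounded primes.* Consider the points with
$$[\Pi_V(\ell^{j_\ell}):\Pi_u(\ell^{j_\ell})]>k\quad\text{for some }\ell\le\ell_0 .$$
Only boundedly many subgroups occur. By Proposition 4.1, these points lie on a cut of degree $O(B^\varepsilon)$. For every other point, Lemma 2.2 gives $L_\ell\subset\Pi_u$ for all $\ell\le\ell_0$.

*Primes up to $B^\delta$.* Consider the points with
$$[\Pi_V(\ell):\Pi_u(\ell)]\ge\ell\quad\text{for some }\ell_0<\ell\le B^\delta .$$
By Lemma 2.3 and Proposition 4.1, they lie on a cut of degree
$$\ll\sum_{\ell\le B^\delta}\ell^{\,n^2(2n^2+1)}(\ell\log B)^cB^{\varepsilon/2}.$$
This is $O(B^\varepsilon)$ if $\delta$ is small enough.

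For every other point and every $\ell$ in this range, $\Pi_u(\ell)$ meets $S(\mathbb F_\ell)^+$ in a subgroup of index less than $\ell$. It therefore contains $S(\mathbb F_\ell)^+$, and Lemma 2.1 gives $L_\ell\subset\Pi_u$.

The union of the cuts constructed so far is the cut in the statement, and (2) is proved.

*Primes above $B^\delta$.* Let $u$ lie off the cut, and put $F=K(u)$. Since $L_2\subset\Pi_u$ is open in $S(\mathbb Q_2)$, the geometric endomorphisms of $A_u$ commute with $S$.

Let $b$ be as in Lemma 3.1. Choose $x\in L_2$ with $\Psi_b(x)\ne0$. Then choose $j$ so that every element of $N(\mathbb Z_2)$ congruent to $x$ modulo $2^j$ lies in $N^\circ$ and is not a zero of $\Psi_b$. These choices depend only on the pair $(\Gamma,L)$.

Let $M$ be the product of the primes that are excluded in (3.2) or divide $2\operatorname{disc}F$. We have $\log|\operatorname{disc}F|\ll\log B$ by [Sil84], so $\log M\ll\log B$. Fix a prime $\nu>e[K:\mathbb Q]$, and put
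$$E=F\bigl(A_u[2^j],\zeta_\nu,M^{1/\nu}\bigr).$$
This field is Galois over $F$, has bounded degree, and is unramified over $\mathbb Q$ outside $\nu M$. Hence $\log|\operatorname{disc}E|\ll\log B$. Every prime of $F$ dividing $M$ ramifies in $E$.

By (3.3), there is a prime $\mathfrak p\nmid M$ with $\mathbf N\mathfrak p\le(\log B)^{O(1)}$ that has a $2$-adic Frobenius congruent to $x$ modulo $2^j$. This Frobenius is $S$-generic by Lemma 3.1. By Lemma 3.2, so is the $\ell$-adic Frobenius for every $\ell$ prime to $\mathfrak p$.

By (3.1), $h_{\rm Fal}(A_u)\ll\log B$. Since $B$ is large, Proposition 4.5 applies to every $\ell>B^\delta$. Lemma 2.1 then gives $L_\ell\subset\Pi_u$ for these primes as well. As $\Pi_u$ is closed, it contains $L$. ∎

## 5. Applications of Theorem 1.2

### 5.1. The Moduli Space

We use three facts about Mumford–Tate groups.

- For $u\in V^{\rm sm}$, the group $\mathrm{MT}(A_u)$ normalizes $S_V$ [And92].
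- The connected $\ell$-adic monodromy group of $A_u$ is contained in $\mathrm{MT}(A_u)_{\mathbb Q_\ell}$ (Deligne).
- These two groups have the same connected center (Vasiu, Ullmo–Yafaev).

For the last two, see [Zyw19a, §2.6].

*Proof of Theorem 1.1.* Let $K=\mathbb Q(\zeta_3)$. Let $X$ be the fine moduli space of $g$-dimensional PPAVs with symplectic level-$3$ structure, embedded by a power of the Hodge bundle.

Given $A/F$, put $F'=F(A[3])$. Then $A_{F'}$ is the base change of the fiber $A_u$ at a point $u\in X(F')$. The degree $[F':\mathbb Q]$ is at most $e_1=3^{n^2}e$. By Faltings's comparison [Fal83], $h(u)\le\log B_1$, where $B_1=(3B)^{c}$ for a fixed $c$.

Apply Theorem 1.2 to $X(e_1,B_1)$ with exponent $\varepsilon/c$. Let $\mathscr E_B$ consist of the fibers at the zero-dimensional members of the collection.

Suppose that $A_{\overline{\mathbb Q}}\notin\mathscr E_B$. Then the subvariety $V$ attached to $u$ has positive dimension. Since $X$ is a fine moduli space, $S_V\ne1$. Moreover $(\Gamma_V,L)$ lies in a fixed finite list, and $\rho_A(G_{F'})$ has index at most $e_1$ in $\Pi_u$.

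(a) First suppose that $\operatorname{End}(A_{\overline{\mathbb Q}})=\mathbb Z$. Then $H_1(A(\mathbb C),\mathbb C)$ is a tensor product of irreducible representations of the simple factors of $S_{\mathbb C}$. The Hodge cocharacter has only two weights, so it is noncentral on exactly one factor. Its Galois conjugates meet every factor, so $S$ is $\mathbb Q$-simple.

Now assume only that $S$ is $\mathbb Q$-simple. The Galois image contains a subgroup of $L$ of index at most $e_1$. So every connected $\ell$-adic monodromy group of $A$ contains $S_V$. Thus $S_V$ is a nontrivial connected semisimple normal subgroup of $\mathrm{MT}(A)$, and therefore $S_V=S$. Comparing connected centers gives the Mumford–Tate conjecture.

The group $L$ is commensurable with $S^+$ and belongs to a finite list. This gives the index bound. For the last assertion, note also that the cyclotomic character of $G_F$ has image of index at most $e$ in $\widehat{\mathbb Z}^\times$.

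(b) The $S_V$-invariants in $H_1(A(\mathbb C),\mathbb Q)$ form a proper Hodge substructure. Since $A$ is geometrically simple, they vanish. So each finite-index subgroup of $\Gamma_V$ has only finitely many fixed points in $(\mathbb Q/\mathbb Z)^n$.

By (3.2), $A_{F'}$ has good reduction above a rational prime $p$ with $e_1+1<p\ll\log B_1$. Torsion injects into the reduction, so $\#A(F)_{\rm tors}\le(\log B_1)^{O(1)}$. This settles the case of bounded $B$.

For large $B$, every prime dividing $\#A(F)_{\rm tors}$ is at most $B_1^\delta$. By conclusion (2) of Proposition 4.2, the torsion subgroup is then fixed by an open subgroup of $L$ of index at most $e_1$. The group $L$ is topologically finitely generated, so there are only finitely many such subgroups. Each of them contains a finite-index subgroup of $\Gamma_V$. This bounds $\#A(F)_{\rm tors}$, without using conclusion (3). ∎

### 5.2. Families

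*Proof of Theorem 1.3.* We have $[\Pi_X:\Pi_u]\le e\,[\Delta_X:\Delta_X\cap\Pi_u]$. This is bounded if $S_X=1$, so assume $S_X\ne1$.

Consider the finitely many standard families used in the proof of Theorem 1.2. Let $Z$ be the union of the closures of the images in $X$ of those connected components of the $\mathcal V_{\overline K}$ that do not dominate $X$.

Let $u\notin Z$, and let $V$ be the subvariety attached to it. If $V$ is a point, then $S_V=1$. Otherwise a dense open subset of $V$ is a component of a fiber in a dominant component $\mathcal V'$.

The image of the fundamental group of this open subset is normal in $\pi_1(\mathcal V'(\mathbb C))$. The latter group has finite-index image in $\pi_1(X(\mathbb C))$. Hence $S_V$ is normal in $S_X$.

If $S_V=S_X$, strong approximation shows that $\Delta_V$ has finite index in $\Delta_X$. This index is bounded, since only finitely many conjugacy classes of subgroups $\Gamma_V\subset\Gamma_X$ occur. Then $[\Pi_X:\Pi_u]$ is bounded as well. This proves the first assertion.

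If $S_X$ is $\mathbb Q$-simple, every remaining $V$ has $S_V=1$. It therefore contributes a single isomorphism class. ∎

*Proof of Corollary 1.4.* Put $G=[\Pi_X,\Pi_X]$. By [LSTX, Propositions 2.5 and 2.6], there is an integer $M$ with the following property. A closed subgroup $H\subset G$ equals $G$ whenever $H(M)=G(M)$ and $H(\ell)=\mathrm{Sp}_{2g}(\mathbb F_\ell)$ for all $\ell\nmid M$.

Let $C$ and $Z$ be as in Theorem 1.3. Replace $M$ by a multiple such that every prime $\ell\nmid M$ exceeds $\max(C,3)$ and satisfies $\Pi_X(\ell)\supset\mathrm{Sp}_{2g}(\mathbb F_\ell)$. Let $\Omega$ be the union of $Z(K)$ and the thin set where $\Pi_u(M)\ne\Pi_X(M)$.

Suppose that $u\notin\Omega$ and $[\Pi_X:\Pi_u]\le C$. For $\ell\nmid M$, the group $\Pi_u(\ell)$ contains the perfect group $\mathrm{Sp}_{2g}(\mathbb F_\ell)$, since proper subgroups of the latter have index at least $\ell$. So $H=[\Pi_u,\Pi_u]$ satisfies the criterion. The other points outside $\Omega$ are counted by Theorem 1.3. ∎

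## Appendix A. Rational Points Without the Zero-Free Half-Plane

**Proposition A.1.** *Let $e=1$. Then Proposition 4.2 holds without Theorem 3.4 for every $V$ with $\Pi_{V,2}\subset N^\circ(\mathbb Q_2)$, where $N$ is the normalizer of $S_V$.*

The condition holds if $S_V=\mathrm{Sp}_{2g}$, because $N=\mathrm{GSp}_{2g}$ is connected. For a family with big monodromy, this is the only case of conclusion (3) used in the proof of Theorem 1.3. The condition also holds for every $V$ if $A[4]$ is constant, because each element of $1+4M_n(\mathbb Z_2)$ generates a group with connected Zariski closure.

We need a higher-dimensional larger sieve, in the spirit of Salberger [Sal23] and Walsh [Wal12].

**Lemma A.2.** *Given $K$, $d$ and $\beta>0$, there is $\eta>0$ with the following property. Fix $c_0$, and let $B$ be large. Let $\Sigma\subset\mathbb P^d(K)$ consist of points with $h\le\log B$. Suppose that $\Sigma$ occupies at most $\eta\,\mathbf N\mathfrak p^d$ residue classes for each prime with $\mathbf N\mathfrak p\le B^\beta$, apart from a set of primes with $\sum\log\mathbf N\mathfrak p\le c_0\log B$. Then $\Sigma$ lies on a hypersurface of degree at most $B^\beta$.*

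*Proof.* Put $E=\lfloor B^\beta\rfloor$ and $s=\binom{E+d}{d}$. Suppose that the monomials of degree $E$ have nonzero determinant at $s$ points of $\Sigma$.

Let $\mathfrak p$ be a nonexceptional prime of norm $q\le E$, and scale the points to be primitive at $\mathfrak p$. Apply Lemma 4.3 with $t=\lfloor(s/2\eta q^d)^{1/d}\rfloor$. For small $\eta$, it shows that the determinant has valuation at least $st/2\gg_d sE\eta^{-1/d}/q$. The product formula now gives
$$\eta^{-1/d}\sum_{\mathfrak p}\frac{\log\mathbf N\mathfrak p}{\mathbf N\mathfrak p}\ll_{K,d}\log B .$$
The exceptional primes would contribute $O(\log\log B)$ to this sum. So by Mertens's theorem the sum is at least $(\beta/2)\log B$. This is a contradiction for small $\eta$. ∎

*Proof of Proposition A.1.* We may assume that $V$ has a smooth rational point, so that it is geometrically irreducible. Let $\gamma$ be as in Proposition 4.5, valid for every group in our finite list. Put $\beta=\min(\varepsilon,\delta/\gamma)$.

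Let $\Sigma$ be the set of $u\in\mathcal V_t(K)$ with $h(u)\le\log B$ that have no odd prime $\mathfrak p$ of norm at most $B^\beta$ at which $(u,t)$ is integral and the $2$-adic Frobenius is $S$-generic. For points outside $\Sigma$, the end of the proof in Section 4.6 applies with such a prime. So it suffices to place $\Sigma$ on a cut of degree $O(B^\varepsilon)$.

Let $\mathcal D$ be the zero set of $\Psi_b$ in the compact group $\mathcal N=N^\circ(\mathbb Z_2)$. For $x\in\mathcal N$, let $m_j(x)$ be the proportion of elements of the coset $x\Delta_{V,2}$ modulo $2^j$ that lie in the reduction of $\mathcal D$. The functions $m_j$ are continuous. They decrease to zero, because $\Psi_b$ does not vanish identically on any coset of $S$. By Dini's theorem, for any $\eta_1>0$ we can fix $j$ with $m_j\le\eta_1$ on all of $\mathcal N$.

Let $\mathfrak p$ be an odd prime, of norm $q$, at which $t$ is an integral point of $\mathcal T$. This excludes a set of primes with $\sum\log\mathbf N\mathfrak p\ll\log B$. The boundary of the special fiber of $\mathcal V_t$ has $O(q^{d-1})$ rational points.

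By Lemma 3.2(a), the Frobenius elements at the rational points of the special fiber lie in one coset of $\Delta_{V,2}$. By the Chebotarev theorem over finite fields, at most $\eta_1q^d+O(q^{d-1/2})$ of these points have Frobenius in $\mathcal D$. The error term is uniform, because the level-$2^j$ covers lie in finitely many families and so have bounded Betti numbers.

By Lemma 3.1, every point of $\Sigma$ reduces either to the boundary or to one of these points, provided $q\le B^\beta$. So $\Sigma$ occupies at most $2\eta_1q^d$ classes, once $q$ exceeds a constant.

Project $\Sigma$ to $\mathbb P^d$ by the linear forms in property (4) of Section 3.2. This commutes with reduction and raises logarithmic heights by $O(1)$. For small $\eta_1$, Lemma A.2 places the image on a hypersurface of degree $O(B^\beta)$. Its pullback is the required cut. ∎
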